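\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bu}{\mathbf{u}}

\title{The grid Ramsey number is $r^{o(r^2)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The grid Ramsey number $G(r)$ is the least $N$ for which every $r$-edge-colouring of $K_N\times K_N$ contains a rectangle whose opposite sides have equal colours. Shelah showed that $G(r)\le r^{\binom{r+1}{2}}+1$, and the improvements of Gy\'arf\'as, Corsten and Mili\'cevi\'c each gain a factor $1-o(1)$. We prove that $G(r)\le\exp\big(r^2(\log r)^{4/5+o(1)}\big)$. In particular, $G(r)=r^{o(r^2)}$.
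\end{abstract}

\section{Introduction}

We view the Cartesian product $K_N\times K_N$ as a grid in which the vertex $(a,b)$ lies in column $a$ and row $b$. Two columns and two rows determine a rectangle. In an edge-colouring of the grid, a rectangle is \emph{alternating} if its two horizontal edges have the same colour and its two vertical edges have the same colour. The grid Ramsey problem asks for the least $N=G(r)$ such that every colouring with $r$ colours has an alternating rectangle. This is the first nontrivial case of the cube lemma in Shelah's proof of the Hales--Jewett theorem~\cite{Shelah}. Graham, Rothschild and Spencer~\cite{GRS} asked whether $G(r)$ is polynomial in $r$. Conlon, Fox, Lee and Sudakov~\cite{CFLS} showed that it is not, by proving $G(r)\ge 2^{\Omega((\log r)^{5/2}/\sqrt{\log\log r})}$.

Shelah's upper bound is $G(r)\le r^{\binom{r+1}{2}}+1$. Among that many columns, two give the same colours to all pairs from a fixed set of $r+1$ rows. Two of these rows give the same colour to the edge between the two columns, and we have an alternating rectangle. Gy\'arf\'as~\cite{Gyarfas} and Corsten~\cite{Corsten} subtracted lower order terms from this bound. The best published bound that we know of is due to Mili\'cevi\'c~\cite{Milicevic}:
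\[G(r)\le\Big(1-\frac{1-o(1)}{128r^2}\Big)r^{\binom{r+1}{2}}.\]
We reduce the order of the exponent.

\begin{theorem}\label{main}
There is an absolute constant $c$ such that, for all large $r$,
\[G(r)\le\exp\Big(c\,r^2(\log r)^{4/5}(\log\log r)^{1/5}\Big).\]
In particular, for every $\epsilon>0$ we have $G(r)\le r^{\epsilon r^2}$ once $r$ is large enough.
\end{theorem}

Any such bound has to use that both sides of the grid are long. Indeed, there are colourings without alternating rectangles that have $\Omega(r^2)$ rows and $r^{r^2/2}e^{-r^2}$ columns~\cite[Theorem~1.3]{CFLS}.

Our starting point is the same as in~\cite{Milicevic}: the pairs of rows on which two columns agree form an $r$-partite graph, so the colouring cannot look random. In~\cite{Milicevic} this saves a factor $1+\Omega(r^{-3})$ in $\Omega(r)$ steps of the pigeonhole argument. Here we save a factor $r^{1-o(1)}$ per edge of $K_{r+1}$.

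The proof is self-contained, but several of its techniques come from elsewhere. Conditioning on some variables to make the others nearly pairwise independent is known as correlation rounding; see Raghavendra and Tan~\cite{RT}. Decompositions of a measure into concentrated pieces appear in the work of Austin~\cite{Austin}. Lemmas~\ref{disjoint} and~\ref{stars} adapt the sifting and positivity arguments of Kelley and Meka~\cite{KM}, which were developed for graphs in~\cite{KLM,FHHK}. Lemma~\ref{blowup} is a counting form of Nikiforov's theorem on blow-ups~\cite{Nikiforov}; see~\cite{GHW,FWZ} for recent quantitative work on that theorem. It serves only as a tool here, and we prove it because we need explicit dependence on the size of the clique.

\section{Proof of Theorem~\ref{main}}

\subsection{Overview of the argument}

As in Shelah's proof, we look for two columns that agree on a clique of $r+1$ rows. There are three steps.

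First we find many columns that agree on a dense bipartite graph of rows. Take $n$ columns, with $n$ somewhat smaller than $r$, and $2k$ rows, with $k$ somewhat larger than $r$, so that all these rows colour the clique on the $n$ columns identically. This event has probability at least $r^{-kn^2}$. It forces the $n$ columns to have pairwise different colours on every edge of a $K_{k,k}$. For random colourings, that would have probability about $e^{-k^2n^2/2r}$, which is much smaller. From this discrepancy we obtain agreement with density $r^{-o(1)}$ in place of $1/r$ (Propositions~\ref{words} and~\ref{pair}).

Next we iterate to obtain $D$ sets of rows, where $D$ tends to infinity slowly, which span many copies of $K_D$ with prescribed colours (Proposition~\ref{config}).

Finally we pass from copies of $K_D$ to complete $D$-partite graphs with parts of size about $r/D$ (Lemma~\ref{blowup}). Only the $O(r^2/D)$ edges inside the parts are left to the pigeonhole principle.

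\subsection{Proof}

Throughout, $r$ is large and logarithms are natural. Put
\[L=\log r,\quad D=\big\lceil (L/\log L)^{1/5}\big\rceil,\quad s=\lceil L^{10D}\rceil,\quad p=s^{-14},\quad S=rs^{-1/3},\quad \kappa=r^2s^{-1/10}.\]
Then $s=r^{o(1)}$, and $s$ grows faster than every fixed power of $L$. Choose an even integer $n\in[rL^2/s^2,2rL^2/s^2]$ and a multiple $k$ of $s$ in $[rL^5,2rL^5]$. Put $d=\lceil 2Lk/\sqrt s\,\rceil$. We shall use the relations
\begin{equation}\label{params}
nL=o(S),\qquad d\log s=o(S),\qquad kL^DS=o(\kappa),\qquad L^DS\le r,\qquad L^D\kappa\le r^2.
\end{equation}
We write $H$, $I$ and $\KL$ for entropy, mutual information and relative entropy.

Let $E=[k]\times[k]$ be the edge set of $K_{k,k}$. A \emph{word} is a colouring $x\colon E\to[r]$. We identify it with a subset of $U=E\times[r]$, and with the indicator vector of that subset. Thus two words are disjoint when they differ on every edge. Partition $E$ into $M=(k/s)^2$ squares of size $s\times s$, called \emph{blocks}. For $z\in\mathbb{R}^U$ and a block $\beta$, let $z_\beta$ be the restriction of $z$ to $\beta\times[r]$. The norm $\|\cdot\|$ is Euclidean.

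For a probability measure $\rho$ on words, let $\bar\rho\in[0,1]^U$ be its mean. A block $\beta$ is \emph{light} for $\rho$ if $\|\bar\rho_\beta\|\le1$. We call $\rho$ \emph{stable} if
\begin{equation}\label{stable}
2\langle\xi,\bar\rho'-\bar\rho\rangle-\|\xi\|^2\le\KL(\rho'\|\rho)
\end{equation}
for every probability measure $\rho'$ and every $\xi$ that is supported on the light blocks and has $\|\xi_\beta\|\le L$ for all $\beta$. Optimizing over $\xi$, we see that a stable measure satisfies
\begin{equation}\label{stable2}
\sum_{\beta\text{ light}}\min\big(\|\bar\rho'_\beta-\bar\rho_\beta\|^2,L^2\big)\le\KL(\rho'\|\rho).
\end{equation}
We shall find stable measures using the energy
\[\Phi(z)=\max\big\{2\langle\psi,z\rangle-\|\psi\|^2\colon\ \|\psi_\beta\|\le2L\text{ for all }\beta\big\}.\]
The maximum is attained at the vector $\psi(z)$ given by $\psi(z)_\beta=z_\beta\min(1,2L/\|z_\beta\|)$. The function $\Phi$ is differentiable, with gradient $2\psi(z)$. Note that $\Phi(\bar\rho)$ is at least the number of blocks that are not light for $\rho$.

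\begin{lemma}\label{decomp}
Every probability measure $\mu$ on words is a finite mixture $\mu=\E\rho$ of stable measures such that $\E\KL(\rho\|\mu)\le\E\Phi(\bar\rho)$.
\end{lemma}

\begin{proof}
Let $g(\rho)=\Phi(\bar\rho)+H(\rho)$. Choose a finite mixture $\mu=\E\rho$ that maximizes $\E g(\rho)$; it exists by Carath\'eodory's theorem and compactness. Comparison with the trivial mixture gives
\[\E\KL(\rho\|\mu)=H(\mu)-\E H(\rho)\le\E\Phi(\bar\rho).\]
Let $\rho$ have positive weight in the mixture. In proving~\eqref{stable} we may assume that the support of $\rho'$ lies in that of $\rho$. For small $\epsilon>0$ we can then write $\rho=\epsilon\rho'+(1-\epsilon)\rho''$ with $\rho''$ a probability measure. Maximality gives $g(\rho)\ge\epsilon g(\rho')+(1-\epsilon)g(\rho'')$. Differentiating at $\epsilon=0$ and writing $\psi=\psi(\bar\rho)$, we get
\[\Phi(\bar\rho')-\Phi(\bar\rho)-2\langle\psi,\bar\rho'-\bar\rho\rangle\le\KL(\rho'\|\rho).\]
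On light blocks we have $\psi=\bar\rho$. So $\psi+\xi$ is admissible in the definition of $\Phi(\bar\rho')$, and substituting it gives~\eqref{stable}.
\end{proof}

Define $\hat\rho(u)=\min(\bar\rho(u),2/s^2)$ if $u$ lies in a light block and $\bar\rho(u)\ge1/(4r)$, and $\hat\rho(u)=0$ otherwise. In a light block the entries of $\bar\rho$ sum to $s^2$. Those above $2/s^2$ contribute at most $s^2/2$, and those below $1/(4r)$ contribute at most $s^2/4$. Hence
\begin{equation}\label{mass}
\|\hat\rho_\beta\|_1\ge s^2/4\ \text{ for every light }\beta,\qquad\text{and}\qquad\|\hat\rho\|^2\le M.
\end{equation}
The next lemma says that samples from stable measures with overlapping means are rarely disjoint.

\begin{lemma}\label{disjoint}
Let $\rho_1,\rho_2$ be stable, let $w=\min(\hat\rho_1,\hat\rho_2)$ coordinatewise, and let $\sigma=\|w\|^2$. Then independent words $x_1\sim\rho_1$ and $x_2\sim\rho_2$ are disjoint with probability at most $3e^{-\sigma/L^2}$.
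\end{lemma}

\begin{proof}
Put $\theta=L^{-2}$ and $\sigma_\beta=\|w_\beta\|^2\le1$. Define $f_i(u)=x_i(u)w(u)/\bar\rho_i(u)$, with value $0$ when $w(u)=0$. Then $f_i\in[0,1]^U$ and $\E f_i=w$.

\emph{Step 1: two samples from the same measure.} Fix $i$ and drop it from the notation. Let $x'$ be an independent copy of $x$, with associated vector $f'$, and set
\[\Psi(t)=\E\prod_\beta\big(1+t\langle f_\beta,f'_\beta\rangle\big)^2.\]
We claim that
\begin{equation}\label{moment}
\Psi(\theta)\le e^{2.2\theta\sigma}.
\end{equation}
Give each block two slots. A \emph{selection} $\bu$ either leaves a slot empty or fills it with a point of $U$ from the block of that slot. Let $|\bu|$ be the number of filled slots, let $f^{\bu}$ be the product of the corresponding entries of $f$, and let $\phi(\bu)=\E f^{\bu}$. Then $\Psi(t)=\sum_{\bu}t^{|\bu|}\phi(\bu)^2$.

Fix $0<t\le\theta$. Give the triple $(x,x',\bu)$ probability $\rho(x)\rho(x')t^{|\bu|}f^{\bu}(f')^{\bu}/\Psi(t)$, and write $\E_t$ for the resulting expectation. Put $\lambda=\E_t|\bu|=t\Psi'(t)/\Psi(t)$. Given $\bu$, the words $x,x'$ are independent with law $\rho_{\bu}=f^{\bu}\rho/\phi(\bu)$. Since $f^{\bu}\le1$, we have $\KL(\rho_{\bu}\|\rho)\le\log(1/\phi(\bu))$.

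Compare the law $t^{|\bu|}\phi(\bu)^2/\Psi(t)$ of $\bu$ with the probability measure $t^{|\bu|}(w^{\bu})^2/\Psi_0$, where $\Psi_0=\prod_\beta(1+t\sigma_\beta)^2\le e^{2t\sigma}$. Relative entropy is nonnegative, $\Psi(t)\ge1$, and every nonzero entry of $w$ is at least $1/(4r)$. Therefore
\begin{equation}\label{klbound}
\E_t\KL(\rho_{\bu}\|\rho)\le\E_t\log\frac1{\phi(\bu)}\le\E_t\log\frac1{w^{\bu}}+\frac12\log\frac{\Psi_0}{\Psi(t)}\le\lambda\log(4r)+t\sigma.
\end{equation}

Given $x,x'$, a slot of $\beta$ is filled with probability $y/(1+y)\le\min(1,y)$, where $y=t\langle f_\beta,f'_\beta\rangle$. Let $\pi^{\bu}$ be the mean of $f$ under $\rho_{\bu}$. Jensen's inequality, applied conditionally on $\bu$, gives
\[\lambda\le2\,\E_t\sum_\beta\min\big(1,t\|\pi^{\bu}_\beta\|^2\big).\]
Only light blocks contribute. For these,
\[\|\pi^{\bu}_\beta\|^2\le1.05\,\sigma_\beta+21\|\pi^{\bu}_\beta-w_\beta\|^2\le1.05\,\sigma_\beta+21\|(\bar\rho_{\bu}-\bar\rho)_\beta\|^2.\]
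Using $t\le\theta=L^{-2}$, then~\eqref{stable2} and~\eqref{klbound}, we obtain
\[\lambda\le2.1t\sigma+42\theta\,\E_t\KL(\rho_{\bu}\|\rho)\le2.1t\sigma+42\theta\big(\lambda\log(4r)+t\sigma\big).\]
As $\theta\log(4r)=o(1)$, this gives $\lambda\le2.2t\sigma$, that is, $\Psi'(t)/\Psi(t)\le2.2\sigma$. Integrating proves~\eqref{moment}.

\emph{Step 2: the linear terms.} Suppose that the event $\langle f_i,w\rangle<0.95\sigma$ has positive probability, and let $\rho'$ be $\rho_i$ conditioned on it. Apply~\eqref{stable} with $\xi(u)=-w(u)^2/(20\bar\rho_i(u))$ on the support of $w$ and $\xi(u)=0$ elsewhere. We have $\|\xi\|^2\le\sigma/400$ and $\langle\xi,\bar\rho'-\bar\rho_i\rangle\ge\sigma/400$. So the event has probability at most $e^{-\sigma/400}$.

\emph{Step 3: a reflection.} Let $v_{i,\beta}=(1,\sqrt\theta f_{i,\beta})$. Let $R_\beta$ be the orthogonal map that fixes $(1,\sqrt\theta w_\beta)$ and negates its orthogonal complement. Set
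\[Q=\prod_\beta\langle v_{1,\beta},R_\beta v_{2,\beta}\rangle^2\ge0.\]
The tensor $V_i=\E\bigotimes_\beta v_{i,\beta}^{\otimes2}$ has $\|V_i\|^2\le e^{2.2\theta\sigma}$ by~\eqref{moment}. By independence and Cauchy--Schwarz,
\[\E Q=\Big\langle V_1,\Big(\bigotimes_\beta R_\beta^{\otimes2}\Big)V_2\Big\rangle\le e^{2.2\theta\sigma}.\]
Let $\ell_{i,\beta}=\langle f_{i,\beta},w_\beta\rangle$. This lies in $[0,2]$, because a word has $s^2$ points in each block and $w\le2/s^2$. If $x_1$ and $x_2$ are disjoint, then
\[\langle v_{1,\beta},R_\beta v_{2,\beta}\rangle=\frac{2(1+\theta\ell_{1,\beta})(1+\theta\ell_{2,\beta})}{1+\theta\sigma_\beta}-1\ge\exp\big(1.99\theta(\ell_{1,\beta}+\ell_{2,\beta})-2.01\theta\sigma_\beta\big),\]
by Taylor expansion. If also $\langle f_i,w\rangle\ge0.95\sigma$ for both $i$, it follows that $Q\ge e^{3.4\theta\sigma}$. By Markov's inequality and Step~2, the words are disjoint with probability at most $e^{-1.2\theta\sigma}+2e^{-\sigma/400}\le3e^{-\theta\sigma}$.
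\end{proof}

Call $F\subset E$ \emph{admissible} if $|F|\ge M/48$ and $F$, as a bipartite graph, has maximum degree at most $d$.

\begin{proposition}\label{words}
Let $x_1,\dots,x_n$ be exchangeable random words that are always pairwise disjoint, and let $\mu$ be the law of $x_1$. Suppose that
\[\sum_iH(x_i)-H(x_1,\dots,x_n)\le2n^2kL.\]
Then there is an admissible $F$ such that two independent samples from $\mu$ agree on all of $F$ with probability at least $s^{-10|F|}$.
\end{proposition}

\begin{proof}
For $0\le j<n$, let $h_j=I(x_{j+1};x_1,\dots,x_j)$. These numbers sum to at most $2n^2kL$. By exchangeability,
\[h_{j+1}-h_j=I(x_{j+1};x_{j+2}\mid x_1,\dots,x_j)\ge0.\]
Hence $h_{n/2}\le4nkL$, and some $j<n/2$ has $h_{j+1}-h_j\le8kL$. Fix this $j$ and put $z=(x_1,\dots,x_j)$. From now on $i,i'$ range over the last $l=n/2$ indices.

Given $z$, all the $x_i$ have the same law $\mu_z$. Decompose $\mu_z$ by Lemma~\ref{decomp}. Independently for each $i$, sample a component $\rho_i$ of this mixture from its conditional distribution given $x_i$. Thus $x_i$ has law $\rho_i$ given $(z,\rho_i)$. Write $\sigma_{ii'}=\|\min(\hat\rho_i,\hat\rho_{i'})\|^2$. For $i\ne i'$, let $\nu_{ii'}$ be the law of $(x_i,x_{i'})$ given $(z,\rho_i,\rho_{i'})$. It is supported on disjoint pairs, so the chain rule and Lemma~\ref{disjoint} give
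\[8kL\ge I(x_i;x_{i'}\mid z)=I\big((x_i,\rho_i);(x_{i'},\rho_{i'})\mid z\big)\ge\E\KL(\nu_{ii'}\|\rho_i\otimes\rho_{i'})\ge\frac{\E\sigma_{ii'}}{L^2}-\log3.\]
So $\E\sigma_{ii'}\le9kL^3$ for $i\ne i'$, while $\sigma_{ii}\le M$.

For real numbers $t_1\ge\dots\ge t_l\ge0$, Cauchy--Schwarz gives
\[\sum_{q,q'}\min(t_q,t_{q'})^2=\sum_q(2q-1)t_q^2\ge\frac{(\sum_qt_q)^2}{1+\log l}\ge\frac{(\sum_qt_q)^2}{L}.\]
Apply this at each of the $rk^2$ points of $U$, and use Cauchy--Schwarz again. We find that
\[\frac{\big(\sum_i\E\|\hat\rho_i\|_1\big)^2}{rk^2L}\le\sum_{i,i'}\E\sigma_{ii'}\le lM+9l^2kL^3.\]
If $\rho_i$ had at least $M/2$ light blocks on average, then $\E\|\hat\rho_i\|_1\ge k^2/8$ by~\eqref{mass}. Dividing by $l^2k^2$, we would get
\[\frac1{64rL}\le\frac1{ls^2}+\frac{9L^3}{k}\le\frac{11}{rL^2},\]
which is false. Therefore $\E\Phi(\bar\rho_i)\ge M/2$. On the other hand,
\[\E\KL(\rho_i\|\mu)=\E\KL(\rho_i\|\mu_z)+h_j\le\E\Phi(\bar\rho_i)+4nkL\le\E\Phi(\bar\rho_i)+M/2.\]
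So some measure $\rho$ satisfies $3\Phi(\bar\rho)-\KL(\rho\|\mu)\ge M/2$. Let $\psi=\psi(\bar\rho)$. Since $\Phi(\bar\rho)\le2\langle\psi,\bar\rho\rangle$, Jensen's inequality gives
\begin{equation}\label{tilt}
\log\E_{x\sim\mu}e^{6\langle\psi,x\rangle}\ge6\langle\psi,\bar\rho\rangle-\KL(\rho\|\mu)\ge M/2.
\end{equation}

It remains to extract $F$. Let $\Lambda=\{u\colon\psi(u)\ge1/(24s^2)\}$. As $0\le\psi\le\bar\rho$, we have $|\Lambda|\le24s^2k^2=24s^4M$. For a word $x$, regard the numbers $\psi(u)$, $u\in x\cap\Lambda$, as weights on edges of $K_{k,k}$. They lie in $[0,1]$ and sum to at least $\langle\psi,x\rangle-M/24$. Each vertex meets $k/s$ blocks, in $s$ edges each, so by Cauchy--Schwarz its weighted degree is at most $(k/s)\cdot2L\sqrt s\le d$. By the integrality of flows, there is a set $P(x)\subset x\cap\Lambda$ with $|P(x)|\ge\langle\psi,x\rangle-M/24$ whose underlying graph has maximum degree at most $d$.

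Now~\eqref{tilt} gives $\E e^{6|P(x)|}\ge e^{M/4}$, and so
\[\sum_{P\subset\Lambda,\ |P|\ge M/48}e^{6|P|}\,\Prb\big(P(x)=P\big)\ge e^{M/4}-e^{M/8}\ge1.\]
For $f\ge M/48$, the set $\Lambda$ has at most $(e|\Lambda|/f)^f\le(O(s^4))^f$ subsets of size $f$. Hence some $P$ in the sum has $\Prb(P(x)=P)\ge s^{-5|P|}$. Take $F$ to be its underlying graph.
\end{proof}

We now turn to the grid. Fix $N\ge e^{3r^2}$ and an $r$-edge-colouring of $K_N\times K_N$ without alternating rectangles. Write $\chi_b(a,a')$ for the colour of the edge between columns $a,a'$ in row $b$, and $\chi^a(b,b')$ for the colour of the edge between rows $b,b'$ in column $a$. By convention, $\chi_b(a,a)=\chi^a(b,b)=1$. Columns $a,a'$ \emph{agree} on $(b,b')$ if $\chi^a(b,b')=\chi^{a'}(b,b')$.

A \emph{system} $(A,B,Y)$ consists of a set $A$ of columns, a set $B$ of rows, and a subset $Y(a)\subset B$ for each $a\in A$. It has \emph{cost at most $j$} if
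\[|A|,|B|\ge e^{-j\kappa}N\qquad\text{and}\qquad|Y(a)|\ge e^{-jS}|B|\ \text{ for all }a\in A.\]

\begin{proposition}\label{pair}
Let $(A,B,Y)$ have cost at most $j$, where $j\le L^D$. Then there are a column $a^*$ and systems $(A',B',X)$ and $(A',B',X')$ of cost at most $j+1$, with $A'\subset A$, such that the following holds for every $a\in A'$. The sets $X(a)$ and $X'(a)$ lie in $Y(a)$, and $a$ agrees with $a^*$ on a proportion at least $2p$ of $X(a)\times X'(a)$.
\end{proposition}

\begin{proof}
Choose columns $a_1,\dots,a_{2n}\in A$ and rows $\bb=(b_1,\dots,b_k,b'_1,\dots,b'_k)\in B^{2k}$ independently and uniformly. Let $\Gamma$ be a graph whose vertex set lies in $[2n]$. Given the columns, partition $\bigcap_{i\in V(\Gamma)}Y(a_i)$ into \emph{$\Gamma$-classes} according to the colours $\chi_b(a_i,a_{i'})$, $ii'\in E(\Gamma)$. Let $\mathcal{E}(\Gamma)$ be the event that all $2k$ rows lie in one $\Gamma$-class. Its probability is
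\[Z(\Gamma)=\E\sum_{\Gamma\text{-classes }T}\big(|T|/|B|\big)^{2k}.\]
Adding an edge splits each class into at most $r$ parts, so it decreases $Z$ by a factor of at most $r^{2k}$. Let $A_{\bb}$ be the set of $a\in A$ for which $Y(a)$ contains all the rows of $\bb$, and let $\alpha=|A_{\bb}|/|A|$. An edgeless graph on $l$ vertices has $Z=\E\alpha^l\ge e^{-2kjSl}$.

From now on $\Gamma$ is the union of the cliques on $\{1,\dots,n\}$ and $\{n+1,\dots,2n\}$, and $\Gamma^-$ is obtained from it by deleting vertex $1$. Put $\alpha_0=e^{-2kjS}r^{-2kn}$. Given $\mathcal{E}(\Gamma^-)$, the probability that $\alpha<\alpha_0$ is at most
\[\alpha_0^{2n-1}/Z(\Gamma^-)\le r^{-2kn(2n-1)+2kn^2}\le1/2.\]
Restoring first vertex $1$ and then its edges, and using~\eqref{params}, we get
\begin{equation}\label{ratio}
Z(\Gamma)\ge\tfrac12\alpha_0r^{-2kn}Z(\Gamma^-)\ge e^{-2k(j+1/4)S}Z(\Gamma^-).
\end{equation}

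For the rest of the proof, $\Prb$ denotes probability conditioned on $\mathcal{E}(\Gamma)$. Let $T\subset T^-$ be the $\Gamma$-class and the $\Gamma^-$-class that contain the rows. Given the columns and $T$, the rows are independent and uniform in $T$. Call $T$ \emph{large} if
\[|T|\ge e^{-(j+1/2)S}|T^-|\qquad\text{and}\qquad|T|\ge e^{-\kappa}|B|.\]
Each $\Gamma^-$-class contains at most $r^n$ $\Gamma$-classes. So by~\eqref{ratio}, the first condition fails with probability at most $r^ne^{-kS/2}$. Since $Z(\Gamma)\ge r^{-2kn^2}e^{-4knjS}=e^{-o(k\kappa)}$, the second fails with probability at most $r^{n^2}e^{-2k\kappa}/Z(\Gamma)\le e^{-k\kappa}$. Thus
\begin{equation}\label{large}
\Prb(T\text{ is not large})\le e^{-kS/3}.
\end{equation}

We have $|A|,|B|\ge e^{2r^2}$, and a large class has at least $e^{r^2}$ rows. So the rows are distinct with probability $1-o(1)$. The same holds for the columns: by symmetry and~\eqref{ratio}, a repetition has probability at most $4n^2Z(\Gamma^-)/(|A|Z(\Gamma))=o(1)$.

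Given $\bb$, the tuples $(a_1,\dots,a_n)$ and $(a_{n+1},\dots,a_{2n})$ are independent and uniform on the same permutation-invariant subset of $A_{\bb}^n$. Let $\zeta$ be the density of this subset. With expectations over uniform $\bb$, we have $Z(\Gamma)=\E\alpha^{2n}\zeta^2\ge r^{-2kn(n-1)}\E\alpha^{2n}$. Hence $\Prb(\zeta<r^{-kn^2})\le r^{-2kn}$. Call $\bb$ \emph{good} if its rows are distinct, $\zeta\ge r^{-kn^2}$, and $a_1,\dots,a_n$ are distinct with probability at least $1/2$ given $\bb$. Then $\Prb(\bb\text{ is good})\ge1/2$.

Fix a good $\bb$ and condition on $a_1,\dots,a_n$ being distinct. Define words by $x_i(u,u')=\chi^{a_i}(b_u,b'_{u'})$. They are exchangeable. They are also pairwise disjoint, because there is no alternating rectangle. The tuple of columns is uniform on a subset of $A_{\bb}^n$ of density at least $r^{-kn^2}/2$, so
\[\sum_{i\le n}H(a_i)-H(a_1,\dots,a_n)\le2n^2kL.\]
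By data processing the same bound holds for the words, and Proposition~\ref{words} applies. Let $\mathcal{A}_F$ be the event that $a_1$ and $a_{n+1}$ agree on $(b_u,b'_{u'})$ for all $(u,u')\in F$. We have shown that each good $\bb$ has an admissible $F$ with $\Prb(\mathcal{A}_F\mid\bb)\ge\frac14s^{-10|F|}$. Therefore
\[\sum_{F\text{ admissible}}s^{10|F|}\,\Prb(\mathcal{A}_F)\ge1/8.\]
There are at most $(48es^2)^f$ admissible sets of size $f$. So we may fix an admissible $F$ with
\begin{equation}\label{agree}
\Prb(\mathcal{A}_F)\ge s^{-13|F|}.
\end{equation}

Put $\eta=p^d/d$. Given the columns, join two rows if $a_1$ and $a_{n+1}$ agree on them. Call $T$ \emph{dense} if there are $X,X'\subset T$, each of size at least $\eta|T|$, such that a proportion at least $2p$ of $X\times X'$ is joined. We claim that, given the columns and a class $T$ that is not dense, $\mathcal{A}_F$ has probability at most $(4p)^{|F|}$.

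To see this, expose $b_1,\dots,b_k$ in turn. For each $u'\in[k]$, let $e_{u'}$ be the number of exposed rows $b_u$ with $(u,u')\in F$, and let $T_{u'}$ be their common neighbourhood in $T$. Set $w_{u'}=\max(|T_{u'}|/|T|,(2p)^{e_{u'}})$. This never increases. When we expose $b_u$ with $(u,u')\in F$, it is multiplied by at most $2p$, except with probability at most $\eta$. Indeed, this is automatic if $|T_{u'}|<\eta|T|$, and otherwise it holds because $T$ is not dense. So if $u$ has degree $g\ge1$ in $F$, exposing $b_u$ multiplies the expectation of $\prod_{u'}w_{u'}$ by at most $(2p)^g+d\eta\le(4p)^g$. At the end, this product bounds the conditional probability of $\mathcal{A}_F$. The claim follows.

By the claim, \eqref{agree} and~\eqref{params}, the class $T$ is dense with probability at least $\frac12s^{-13kd}\ge2e^{-kS/3}$. By~\eqref{large}, it is both dense and large with probability at least $e^{-kS/3}$. For each choice of $a_2,\dots,a_{2n}$ and of a $\Gamma^-$-class $B'$, let $A'$ be the set of $a_1$ for which $B'$ contains a dense and large $\Gamma$-class. Make the choice that maximizes $|A'|$. Since $\sum_{T\subset B'}|T|^{2k}\le|B'|^{2k}$ for every $\Gamma^-$-class $B'$, we have
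\[e^{-kS/3}Z(\Gamma)\le\frac{|A'|}{|A|}Z(\Gamma^-).\]
So $|A'|\ge e^{-\kappa}|A|$ by~\eqref{ratio} and~\eqref{params}. Take $a^*=a_{n+1}$, and for $a\in A'$ let $X(a),X'(a)$ be the sets witnessing density. Largeness gives $|B'|\ge e^{-\kappa}|B|$ and
\[|X(a)|,|X'(a)|\ge\eta e^{-(j+1/2)S}|B'|\ge e^{-(j+1)S}|B'|.\qedhere\]
\end{proof}

To pass from edges to cliques we need a lemma on common neighbourhoods. Let $X,Y$ be finite probability spaces. A function $W\colon X\times Y\to[0,e^C]$ is \emph{$(K,C)$-spread} if $\E_xW(x,y)=1$ for every $y$, and
\begin{equation}\label{spread}
\E_{x,y}W(x,y)g(x)h(y)\le e^{C/K}(\E g\cdot\E h)^{1-1/K}
\end{equation}
for all indicator functions $g,h$. By integration over level sets and concavity, \eqref{spread} then holds for all $g,h$ with values in $[0,1]$.

\begin{lemma}\label{stars}
Let $C\ge l\ge1$ and $K\ge100l^2C$. For $i\in[l]$, let $W_i$ be $(K,C)$-spread on $X\times Y_i$. If the probability measure $\nu$ on $Y_1\times\dots\times Y_l$ has density at most $e^C$ with respect to the product measure, then
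\[\E_{y\sim\nu}\E_x\prod_{i\le l}W_i(x,y_i)\ge1-700l^2C/K.\]
\end{lemma}

\begin{proof}
Put $\delta=C/K$ and $Z_i=\E_x\prod_{u\le i}W_u(x,y_u)$, where the $y_u$ are independent. In this proof $\|\cdot\|_q$ is the $L^q$ norm of a random variable, and inner products are taken in $L^2(X)$.

We first bound the upper tail. Let $t\ge0$, and fix $y_1,\dots,y_{u-1}$ with $Z_{u-1}\le e^{(u-1)t}$. Apply~\eqref{spread} to $W_u$, with $g=\prod_{v<u}e^{-C}W_v(\cdot,y_v)$ and with $h$ the indicator of the set of $y_u$ for which $Z_u>e^{ut}$. This shows that the set has measure at most $e^{uC-Kt}$. Summing over $u$ gives $\Prb(Z_i>e^{it})\le e^{2iC-Kt}$. So $\log Z_i$ is stochastically dominated by $\Theta=i(2iC+\xi)/K$, where $\xi$ is a standard exponential variable. For $i\le2l$ and $1\le q\le3C$ we conclude that
\begin{equation}\label{upper}
\|(Z_i-1)_+\|_q\le\|\Theta\|_{2q}\|e^\Theta\|_{2q}\le16i^2\delta.
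\end{equation}
Here $Z_i$ may be formed from any $i\le2l$ of the given functions, with repetitions allowed, as long as their second arguments are independent.

Let $q_l$ be the least even integer with $q_l\ge C$, and put $q_i=q_l+2(l-i)\le3C$. We show by induction that
\[\|Z_i-1\|_{q_i}\le256i^2\delta.\]
This is clear for $i=1$, as $Z_1=1$. For the inductive step, put $q=q_{i+1}$, $f=\prod_{u\le i}W_u(\cdot,y_u)$ and $g=W_{i+1}(\cdot,y_{i+1})$. Let $f',g'$ be independent copies, and put
\[U_f=\langle f-1,f'-1\rangle,\qquad U_g=\langle g-1,g'-1\rangle.\]
All moments of $U_f$ are nonnegative, since $\E U_f^v$ is the squared norm of $\E(f-1)^{\otimes v}$. As $q+1$ is odd, this gives $\|U_f\|_{q+1}\le2\|(U_f)_+\|_{q+1}$. Also
\[U_f=(\langle f,f'\rangle-1)-(\langle f,1\rangle-1)-(\langle f',1\rangle-1).\]
So~\eqref{upper} and the induction hypothesis give $\|U_f\|_q\le2(64+512)i^2\delta$. In the same way $\|U_g\|_q\le128\delta$. Finally, $Z_{i+1}-Z_i=\langle f-1,g-1\rangle$, and
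\[\E\langle f-1,g-1\rangle^q=\big\langle\E(f-1)^{\otimes q},\E(g-1)^{\otimes q}\big\rangle\le\big(\E U_f^q\cdot\E U_g^q\big)^{1/2}.\]
Thus $\|Z_{i+1}-Z_i\|_q\le384i\delta$, which completes the induction.

By H\"older's inequality, $\E_\nu|Z_l-1|\le e^{C/q_l}\|Z_l-1\|_{q_l}\le700l^2\delta$.
\end{proof}

An \emph{$i$-configuration} of cost at most $j$ consists of systems $(A',B_u,Y_u)$, $u\in[i]$, each of cost at most $j$, and columns $a^*_1,\dots,a^*_{i-1}$, with the following property. For every $a\in A'$, a proportion at least $p^{i^2}$ of the tuples $(b_1,\dots,b_i)\in\prod_uY_u(a)$ satisfy
\begin{equation}\label{clique}
a\text{ agrees with }a^*_u\text{ on }(b_u,b_v)\text{ whenever }u<v.
\end{equation}
The configuration lies \emph{inside} $(A,B,Y)$ if $A'\subset A$ and $Y_u(a)\subset Y(a)$ for all $u$ and all $a\in A'$.

\begin{proposition}\label{config}
Let $1\le i\le D$ and $j+L^i\le L^D$. Inside every system of cost at most $j$ there is an $i$-configuration of cost at most $j+L^i$.
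\end{proposition}

\begin{proof}
The case $i=1$ is trivial. We deduce the statement for $i+1$ from that for $i$. Put $C=D^2\log(1/p)$ and $K=1400D^2C$.

Apply Proposition~\ref{pair} to obtain $a^*$, $X$ and $X'$. For a column $a$, join two rows if $a$ and $a^*$ agree on them. Keep only those rows of $X'(a)$ that have at least $p|X(a)|$ neighbours in $X(a)$. At least a proportion $p$ of the rows remain. We now have two systems $X,X'$ of cost at most $j+2$ on a common set of columns, and for $\omega=p$,
\begin{equation}\label{degree}
\text{every row of }X'(a)\text{ has at least }\omega|X(a)|\text{ neighbours in }X(a).
\end{equation}

We repeat the following step. Apply the induction hypothesis inside $X'$, obtaining an $i$-configuration $Y_1,\dots,Y_i$ on a set of columns $A'$. For $a\in A'$, give $X(a)$ and $Y_u(a)$ the uniform measures. Define $W_u(x,y)$ to be the indicator that $x$ and $y$ are joined, divided by the proportion of $X(a)$ that is joined to $y$. Then $\E_xW_u(x,y)=1$ and $W_u\le1/\omega\le1/p$.

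\medskip\noindent\textbf{Case 1: for at least half of the $a\in A'$, all the $W_u$ are $(K,C)$-spread.} For such a column $a$, apply Lemma~\ref{stars} with $\nu$ uniform on the tuples satisfying~\eqref{clique}. On average these tuples have at least $\frac12p^i|X(a)|$ common neighbours in $X(a)$. Since $\frac12p^{i^2+i}\ge p^{(i+1)^2}$, placing $X$ and $a^*$ first gives an $(i+1)$-configuration on these columns. We stop.

\medskip\noindent\textbf{Case 2: otherwise.} Pass to a proportion at least $1/(2i)$ of $A'$ for which~\eqref{spread} fails with the same $u$. For each remaining $a$ there is a rectangle $X^*\times Y^*\subset X(a)\times Y_u(a)$, of some measure $\gamma$, on which the average of $W_u$ exceeds $e^{C/K}\gamma^{-1/K}$. As $W_u\le1/\omega$, we have $\gamma\ge p^K$, and the rectangle has edge density at least $\omega e^{C/K}$. So a proportion at least $pC/(2K)$ of the rows of $Y^*$ have at least $\omega e^{C/2K}|X^*|$ neighbours in $X^*$. Replace $X(a)$ by $X^*$. Replace $X'(a)$ by this set of rows, regarded as a subset of $B_u$. Then~\eqref{degree} holds with $\omega e^{C/2K}$ in place of $\omega$.

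\medskip
Since $K\log(1/p)=L^{O(1)}=o(S)$, each step raises the cost by at most $L^i+1$. Since $\omega\le1$ throughout, there are $O(D^2\log(1/p))=o(L)$ steps. So the cost never exceeds $j+L^{i+1}$. This also justifies each use of the induction hypothesis.
\end{proof}

The last lemma concerns an arbitrary $D$-partite graph. A \emph{clique} here has one vertex in each part.

\begin{lemma}\label{blowup}
Let $m\ge C\ge D\ge2$, with $m$ an integer. Suppose that in a graph with parts $V_1,\dots,V_D$, a proportion at least $e^{-C}$ of $V_1\times\dots\times V_D$ consists of cliques. Choose $m$ vertices from each part, independently and uniformly. With probability at least $\exp(-10^5m^2D^3C)$, every two chosen vertices from different parts are adjacent.
\end{lemma}

\begin{proof}
Put $K=10^4D^3m$. A \emph{box} is a product $\mathbf X=X_1\times\dots\times X_D$ of nonempty sets $X_i\subset V_i$. Let $\tau(\mathbf X)$ be its proportion of cliques, and set
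\[\vol(\mathbf X)=\prod_i|X_i|/|V_i|,\qquad\val(\mathbf X)=\tau(\mathbf X)\vol(\mathbf X)^{1/K}.\]
Call a box \emph{extremal} if no sub-box has greater value.

\medskip\noindent\emph{Claim.} Let $\mathbf X$ be extremal with $\val(\mathbf X)\ge e^{-2C}$, and let $i\in[D]$. For at least a quarter of the $x\in X_i$, there is a sub-box of value at least $e^{-C/(Dm)}\val(\mathbf X)$ whose parts other than the $i$th lie in the neighbourhood of $x$.

\medskip
We may take $i=1$. Let $\lambda(x)\val(\mathbf X)$ be the greatest value of a sub-box with this property, so that $\lambda(x)\le1$. Let $\mu_u$ be uniform on $X_u$, let $\nu$ be uniform on the cliques of $\mathbf X$, and write $\nu_u$ and $\nu_{1u}$ for marginals of $\nu$. Every sub-box $\mathbf X'$ satisfies
\begin{equation}\label{box}
\nu(\mathbf X')=\frac{\val(\mathbf X')}{\val(\mathbf X)}\prod_u\mu_u(X'_u)^{1-1/K}\le\prod_u\mu_u(X'_u)^{1-1/K}.
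\end{equation}
Deleting a single vertex in~\eqref{box} shows that $\nu_u\ge(1-1/K)\mu_u$ pointwise. Also $\nu\le e^{2C}\prod_u\mu_u$. It follows that $\nu$ has density at most $e^{3C}$ with respect to $\prod_u\nu_u$. Together with~\eqref{box}, it also follows that for $u\ge2$ the function
\[W_u(x,y)=\frac{\nu_{1u}(x,y)}{\nu_1(x)\nu_u(y)}\]
is $(K,3C)$-spread on $(X_1,\nu_1)\times(X_u,\nu_u)$. Set $z(x)=\E_{y\sim\nu}\prod_{u\ge2}W_u(x,y_u)$. By Lemma~\ref{stars},
\[\E_{x\sim\nu_1}z(x)\ge1-2100D^2C/K.\]
The function $e^{-3C}W_u(x,\cdot)$ takes values in $[0,1]$, is supported on neighbours of $x$, and has $\mu_u$-mean at most $e^{-3C}/(1-1/K)$. Apply the equality in~\eqref{box} to the level sets of these functions and use concavity. This gives $z(x)\le\lambda(x)e^{4CD/K}$. Hence
\[\E_{x\sim\nu_1}\big(1-\lambda(x)\big)\le2200D^2C/K=0.22\,C/(Dm).\]
By Markov's inequality, $\lambda(x)\ge e^{-C/(Dm)}$ on a set of $\nu_1$-measure at least $1/2$. By~\eqref{box}, this set has $\mu_1$-measure at least $1/4$. The claim is proved.

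Start with an extremal box of value at least $e^{-C}$ and perform $m$ rounds. In each round, for $i=1,\dots,D$, pick uniformly one of the vertices of $X_i$ given by the claim, and pass to a corresponding sub-box of greatest value. This sub-box is again extremal. The value stays at least $e^{-2C}$, so the volume stays at least $e^{-2CK}$. Every sequence produced has the required adjacencies.

The boxes are nested. So in each round, the product of the ratios $|X_i|/|V_i|$ at the moments of choice is at least $e^{-2CK}$. Therefore no sequence is more than $(4^De^{2CK})^m$ times as likely under this process as under uniform sampling. The sequences produced thus make up a proportion at least $(4^De^{2CK})^{-m}\ge\exp(-10^5m^2D^3C)$ of all sequences.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $m=\lceil(r+1)/D\rceil$ and $C=D^2\log(1/p)$, so that $m\ge C\ge D$ and $Dm\le2r$. Let
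\[\gamma=\exp(-2r^2-10^5m^2D^3C).\]
Suppose that $N\ge e^{3r^2}\gamma^{-1}r^{Dm^2}$ and that $K_N\times K_N$ has an $r$-edge-colouring without alternating rectangles.

The system with $A=B=Y(a)=[N]$ has cost $0$. By Proposition~\ref{config}, there is a $D$-configuration of cost at most $L^D$. By~\eqref{params}, it satisfies
\[|A'|,|B_u|\ge e^{-r^2}N\qquad\text{and}\qquad|Y_u(a)|\ge e^{-r}|B_u|.\]
Say that a tuple in $B_1^m\times\dots\times B_D^m$ \emph{suits} $a$ if, for all $u<v$, the column $a$ agrees with $a^*_u$ on every pair consisting of a row from the $u$th group and a row from the $v$th group. For $a\in A'$, apply Lemma~\ref{blowup} to the $D$-partite graph defined by~\eqref{clique} on disjoint copies of $Y_1(a),\dots,Y_D(a)$. It shows that a proportion at least $\gamma$ of the tuples suit $a$. The proportion of tuples with a repeated row is at most $4r^2e^{r^2}/N\le\gamma/2$. Hence some tuple of $Dm\ge r+1$ distinct rows suits at least $\gamma|A'|/2>r^{Dm^2}$ columns.

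All these columns agree with one another on pairs of rows from different groups. There are fewer than $Dm^2$ pairs within groups, so two of the columns, $a$ and $a'$, agree on every pair of rows of the tuple. Two of these rows, $b$ and $b'$, have $\chi_b(a,a')=\chi_{b'}(a,a')$. This gives an alternating rectangle, a contradiction. Since $\log(1/p)=O(D\log L)$, we conclude that
\[\log G(r)=O\big(r^2+m^2D^3C+Dm^2L\big)=O\Big(r^2\Big(D^4\log L+\frac LD\Big)\Big)=O\big(r^2L^{4/5}(\log L)^{1/5}\big).\qedhere\]
\end{proof}

\noindent\textbf{Remark.} We have not been able to remove the logarithmic factor entirely, and we do not know whether $G(r)\le2^{O(r^2)}$. The proof of Proposition~\ref{pair} samples more than $r\log r$ rows, so it is too expensive to use when the sets $Y(a)$ have density $e^{-\Omega(r)}$. For this reason we find all $D$ parts before choosing any row of the final clique, and the loss in Lemma~\ref{blowup} then limits $D$.

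\end{document}
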